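\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath,cite}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\oZ}{\operatorname{Z}}\newcommand{\oY}{\operatorname{Y}}
\newcommand{\oL}{\operatorname{L}}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Val}{\operatorname{Val}}\newcommand{\Sim}{\operatorname{Sim}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\St}{\operatorname{St}}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\res}{\operatorname{res}}
\newcommand{\had}{\operatorname{had}}\newcommand{\vol}{\operatorname{vol}}
\newcommand{\one}{\mathbf 1}
\def\lp#1{{\cal P}(\Z^{#1})}

\newtheorem{theorem}{Theorem}
\newtheorem*{theo}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

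\title{Tensor valuations of arbitrary type on lattice polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The translation invariant valuations on lattice polytopes that are equivariant with respect to $\SL_n(\Z)$ or $\GL_n(\Z)$ are classified for every tensor representation, in every dimension and every degree. In dimension at least four they are spanned by Ehrhart valuations and by sums over faces of codimension at most three, weighted by powers of normal vectors or by periods of cusp forms on $\GL_2$ and $\GL_3$. The multiplicity of each irreducible representation is determined. In dimension three there are further valuations, some of which exist precisely when the central $L$-value of a modular form vanishes.
\end{abstract}

\section{Introduction and statement of results}

On convex bodies, tensor valuations are well understood. Alesker \cite{Alesker} showed that the continuous isometry covariant ones are built from Minkowski tensors. Alesker, Bernig \& Schuster \cite{ABS} determined, for each irreducible representation of the rotation group, how many continuous, translation invariant and equivariant valuations take values in it. For lattice polytopes, the classification of tensor valuations was begun by Ludwig \& Silverstein \cite{LS} and has been confined to symmetric powers of $\R^n$. Here we treat tensors of every variance and symmetry type, and so obtain a discrete counterpart of the Alesker--Bernig--Schuster Theorem.

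We write $\lp n$ for the set of convex polytopes with vertices in $\Z^n$ and $\Gamma_n$ for $\GL_n(\Z)$. A map $\oZ$ from $\lp n$ to a vector space is a \emph{valuation} if $\oZ(\emptyset)=0$ and
$$\oZ(P)+\oZ(Q)=\oZ(P\cup Q)+\oZ(P\cap Q)$$
as soon as all four sets belong to $\lp n$. It is \emph{simple} if it vanishes in dimensions below $n$, and \emph{$k$-homogeneous} if $\oZ(jP)=j^k\oZ(P)$ for all integers $j\ge0$. Translation invariance always refers to translations by $\Z^n$. By McMullen \cite{McM77}, a translation invariant valuation is a sum of homogeneous ones of degrees $0,\dots,n$. The homogeneous parts of the number of lattice points are the Ehrhart coefficients $\oL_0,\dots,\oL_n$.

\begin{theo}[Betke \& Kneser \cite{BK}]
The real-valued valuations on $\lp n$ that are invariant under translations and under $\SL_n(\Z)$ have the basis $\oL_0,\dots,\oL_n$.
\end{theo}

For $r\ge2$, the $1$-homogeneous part $\oL^r_1$ of $P\mapsto\frac1{r!}\sum_{x\in P\cap\Z^n}x^r$ is again translation invariant. We call $\oL_k$ and $\oL_1^r$ the \emph{Ehrhart valuations}. The classification in \cite{LS} rests on the following result.

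\begin{theo}[Ludwig \& Silverstein]
For $n\ge3$ and $2\le r\le8$, the multiples of $\,\oL_1^r$ are the only translation invariant and $\SL_n(\Z)$ equivariant valuations with values in $\Sym^r\R^n$.
\end{theo}

\noindent
They also found a new planar valuation of rank nine. Freyer, Ludwig \& Rubey \cite{FLR} then classified the $\Gamma_2$ equivariant valuations with values in $\Sym^r\R^2$ for all $r$; see also \cite{BDFHL}, and \cite{BL} for vector valuations.

A \emph{weight} is a sequence of integers $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$. Let $V_\lambda$ be the irreducible rational representation of $\GL_n(\C)$ with highest weight $\lambda$. Thus $V_{(r,0,\dots,0)}=\Sym^r\C^n$, and $V_{(0,\dots,0,-r)}$ is its dual. Every space of mixed tensors is a direct sum of such representations, and passing to their real forms does not change the dimensions below. Let $\Val_k(\lambda)$ be the space of $k$-homogeneous, translation invariant valuations $\oZ:\lp n\to V_\lambda$ with $\oZ(\phi P)=\phi\oZ(P)$ for all $\phi\in\Gamma_n$. Let $\Sim_k(\lambda)$ be the subspace of simple ones. If only $\SL_n(\Z)$ equivariance is required, the corresponding space is
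$$\Val_k(\lambda)\oplus\Val_k(\lambda+\one),\qquad\one=(1,\dots,1).$$
We call $\lambda$ \emph{flat} if it is an even multiple of $\one$. Adding a flat weight does not change the action of $\Gamma_n$. Valuations of degree zero are constant and exist only for flat $\lambda$, so we assume $k\ge1$ throughout.

Our basic construction is modelled on the Dehn invariant. Let $n=d+m$ and split $\lambda=(\lambda',\lambda'')$ accordingly. The vectors of $V_\lambda$ fixed by all linear maps that induce the identity on $\R^d$ and on $\R^n/\R^d=\R^m$ form a copy of $V_{\lambda'}\otimes V_{\lambda''}$. For each $d$-face $F$ of an $n$-dimensional $P\in\lp n$, choose a vertex $x_F$ of $F$ and $\phi_F\in\Gamma_n$ such that $F'=\phi_F^{-1}(F-x_F)$ lies in $\R^d$. Let $K_F\subset\R^m$ be the cone spanned by the image of $\phi_F^{-1}(P-x_F)$. For $\oZ\in\Sim_k(\lambda')$ and a $\Gamma_m$ equivariant function $\tau$ from cones to $V_{\lambda''}$, the \emph{face sum}
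\begin{equation}\label{facesum}
(\oZ\times\tau)(P)=\sum_F\phi_F\big(\oZ(F')\otimes\tau(K_F)\big)
\end{equation}
does not depend on these choices.

For $m=1$, the function $\tau$ is unique up to a factor, and we speak of a \emph{facet sum}. Here an $(n-1)$-dimensional polytope counts as its own facet twice, once from each side. For $m=2$ and $m=3$, we take for $\tau$ a \emph{cuspidal symbol} (see Section~\ref{prelim}) and set $\oZ\times\tau=0$ in dimensions below $n$. In the plane, cuspidal symbols are the even and odd parts of the periods
$$\int_u^v f(z)\,(ze_1+e_2)^{w-2}\,dz$$
of cusp forms $f$ of weight $w$, where $u,v$ are the rays of the cone, in positive order and read as cusps. For $m=3$, they are the modular symbols \cite{AR} of cusp forms on $\GL_3$.

\begin{theorem}\label{structure}
For $n\ge4$, the space $\Val_k(\lambda)$ is spanned by the Ehrhart valuations that it contains, by facet sums of simple valuations, and by face sums of simple valuations with cuspidal symbols in codimension two and three.
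\end{theorem}

To give the dimensions, we need three sequences. Let $s_w$ be the dimension of the space of cusp forms of weight $w$ for $\SL_2(\Z)$. Let $z_w$ be the number of normalized Hecke eigenforms $f$ in this space with $L(f,w/2)=0$. Let
$$c_g=\dim H^2_{\rm cusp}\big(\SL_3(\Z),V_{(g,0,-g)}\big).$$
Cut the sequence $\lambda$ into consecutive blocks, and give them the following multiplicities. Blocks that are not listed have multiplicity zero.

\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{lll}
\hline
first block&condition&multiplicity\\\hline
$(y,\dots,y)$ of length $k$&$y$ even&$1$\\
$(y+r,y)$&$k=1$, $y$ even, $r\ge3$ odd&$s_{r+1}+s_{r+3}+1$\\
&$k=1$, $y$ odd&$s_{r+1}+s_{r+3}$\\
$(y+g,y,y-h)$&$k=1$, $y$ odd, $g=h+1$&$c_g+c_h$\\
&$k=1$, $y$ even, $h=g+2$&$c_{g+1}$\\
&$k=1$, $y$ even, $g=h+2$&$z_{2g}+z_{2g+2}$\\
&$k=1$, $y$ odd, $h=g+3$&$z_{2h}$\\\hline
later block&&\\\hline
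$(y)$&$y$ odd&$1$\\
$(y+r,y)$&&$s_{r+2}$\\
$(y+g,y,y-g)$&$y$ odd&$c_g$\\\hline
\end{tabular}
\end{center}

\noindent
A cutting is \emph{admissible} if no later block $(y)$ directly follows a later block $(y)$ or a first block $(y+1,\dots,y+1)$ of length $k$. Let $N_k(\lambda)$ be the sum, over all admissible cuttings, of the product of the multiplicities of the blocks.

\begin{theorem}\label{dimension}
For $n\ge2$, $1\le k\le n$ and every weight $\lambda$, we have $\dim\Sim_k(\lambda)=N_k(\lambda)$ and
$$\dim\Val_k(\lambda)=\begin{cases}N_k(\lambda)&\text{for $\lambda_n$ odd},\\ N_k(\lambda)+N_k(\lambda_1,\dots,\lambda_{n-1})+\epsilon&\text{for $\lambda_n$ even}.\end{cases}$$
Here $\epsilon=1$ in the following two cases, and $\epsilon=0$ otherwise:
\begin{itemize}
\item[\rm(i)] $\lambda$ is flat and $k\le n-2$;
\item[\rm(ii)] $k=1$ and $\lambda-(r,0,\dots,0)$ is flat for some $r\ge2$, where $n\ge3$ if $r$ is even and $n\ge4$ if $r$ is odd.
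\end{itemize}
\end{theorem}

For $\lambda=(r,0)$ with $r\ge3$ odd, the dimension is $1+s_{r+1}+s_{r+3}$. This equals the number of partitions of $r$ into parts $2$ and $3$, which is the value found in \cite{FLR}. In particular, the extra valuation of rank nine is due to the cusp form of weight twelve.

Two special cases show what is new beyond symmetric powers of $\R^n$. The first concerns the discrete analogues of the translation invariant Minkowski tensors. We write $\vol$ for lattice normalized volume and $u_F$ for the primitive outer normal of a facet $F$.

\begin{corollary}\label{contra}
For $n\ge4$ and $r\ge2$, the translation invariant and $\SL_n(\Z)$ equivariant valuations with values in $\Sym^r(\C^n)^*$ form a space of dimension $1+s_{r+2}$. It is spanned by $\sum_F\vol(F)\,u_F^r$ and by the $(n-2)$-homogeneous face sums $\vol\times\tau$, where $\tau$ comes from a cusp form of weight $r+2$.
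\end{corollary}

\begin{corollary}\label{Lvalue}
Let $n=3$ and $\lambda=(h-2,1,1-h)$ with $h\ge3$. The span of the facet sums and face sums has codimension $z_{2h}$ in $\Val_1(\lambda)$. Hence it is the whole space if and only if $L(f,h)\ne0$ for every cuspidal eigenform $f$ of weight $2h$.
\end{corollary}

The numbers $z_w$ thus cannot be avoided. The functional equation gives $z_w=s_w$ for $w\equiv2\pmod4$. For $4\mid w$ one expects $z_w=0$, and this was verified for $w\le500$ in \cite{CF}. Symmetric squares give $c_g\ge s_{g+2}$, and Ash \& Pollack \cite{AP} conjectured equality. Our results do not depend on either expectation. Valuations that are only translation covariant are not classified here.

The proof starts from the description of translative scissors congruence by Jessen \& Thorup \cite{JT}, Sah \cite{Sah} and Dupont \cite{Dupont}. It leads to a spectral sequence made of the cohomology of the groups $\Gamma_m$, of which only the degrees up to $m-1$ turn out to matter. We obtain these from Franke's filtration \cite{Franke}, following Li \& Sun \cite{LiSun}, who treated the degrees below $m-1$. The role of $L$-values in the cohomology of $\Gamma_3$ was discovered by Harder \cite{Harder}; see also \cite{BHHM}. Hecke operators were applied to Ehrhart polynomials by Gunnells \& Rodriguez Villegas \cite{GRV}. Ilin \& Ono \cite{IO} recently used the building of $\GL_3$ to solve a related system of period relations.

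\section{Preliminaries}\label{prelim}

Let $\Val^d_k(\lambda)$ consist of the valuations in $\Val_k(\lambda)$ that vanish in dimensions below $d$. Then $\Val_k^n=\Sim_k$, and $\Val_k^k=\Val_k$ by McMullen's decomposition.

\begin{lemma}\label{restrict}
Let $k\le d<n$ and $\lambda=(\lambda',\lambda'')$ with $\lambda'\in\Z^d$. The restriction of $\,\oZ\in\Val_k(\lambda)$ to $\lp d$ vanishes unless $\lambda''$ is flat, and then it belongs to $\Val_k(\lambda')$. Restriction embeds $\Val_k^d(\lambda)/\Val_k^{d+1}(\lambda)$ in $\Sim_k(\lambda')$. For $d=n-1$ and $\lambda_n$ even, the facet sums map onto $\Sim_k(\lambda')$.
\end{lemma}

\begin{proof}
The values on $\lp d$ are fixed by the pointwise stabilizer of $\Z^d$. By Zariski density, they lie in $V_{\lambda'}\otimes(V_{\lambda''})^{\Gamma_{n-d}}$. The second factor is a line if $\lambda''$ is flat and is zero otherwise. The embedding follows because every $d$-dimensional lattice polytope can be moved into $\R^d$.

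Let $P^\xi$ denote the face of $P$ on which the linear form $\xi$ is maximal. Composing a valuation with $P\mapsto P^\xi$ gives a valuation. The facet sum of $\oZ$ is a sum of such compositions over all primitive $\xi$. For $\lambda_n$ even and suitably normalized $\tau$, it restricts to $2\oZ$.
\end{proof}

Let $C_p$ be the direct sum of the spaces $\Lambda^kW_0$ over all flags $W_0\subsetneq\dots\subsetneq W_p=\Q^n$ of subspaces. The alternating sum of the maps that omit one of $W_0,\dots,W_{p-1}$ makes $C_\bullet=C_\bullet(\Q^n)$ a complex, with top degree $n-k$. Let $D_k$ be its space of cycles of degree $n-k$.

Let $P$ be an $n$-dimensional rational polytope. A chain of faces $F_0\subsetneq\dots\subsetneq F_{n-k}=P$ with $\dim F_0=k$ determines a flag of parallel subspaces. By repeatedly taking boundaries it also orients $F_0$, and so gives a volume vector in $\Lambda^kW_0$. The sum over all chains is the \emph{Hadwiger invariant} $\had(P)\in D_k$. We put $\had(P)=0$ for $\dim P<n$. The following theorem holds over any ordered field; see also \cite{Morelli}.

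\begin{theorem}[Jessen \& Thorup \cite{JT}, Sah \cite{Sah}, Dupont \cite{Dupont,DupontBook}]\label{flag}
The complex $C_\bullet$ has no homology below degree $n-k$. The simple, translation invariant and $k$-homogeneous valuations on rational polytopes with values in a rational vector space $M$ are precisely the maps $\varphi\circ\had$, with a unique $\varphi\in\Hom(D_k,M)$.
\end{theorem}

A $k$-homogeneous, translation invariant valuation on $\lp n$ extends to rational polytopes by $\oZ(P)=j^{-k}\oZ(jP)$. The extension is invariant under rational translations and satisfies inclusion-exclusion \cite{McM09}. Since $\had(\phi P)=\det\phi\cdot\phi\had(P)$ for $\phi\in\Gamma_n$, we obtain
\begin{equation}\label{simhom}
\Sim_k(\lambda)=\Hom_{\Gamma_n}(D_k,V_{\lambda+\one}).
\end{equation}

Let $B_\bullet(\Q^m)$ be the analogous complex of flags $0\ne W_0\subsetneq\dots\subsetneq W_p=\Q^m$ with coefficients in $\Q$. By the Solomon--Tits Theorem, its only homology is the Steinberg module $\St_m$, in degree $m-1$. The signed sum of the complete chains of faces of a pointed $m$-dimensional rational cone $K$ is an element $\had(K)\in\St_m$. A \emph{symbol} of weight $\eta$ is an element
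$$\tau\in\Hom_{\Gamma_m}(\St_m,V_{\eta+\one}),$$
which we evaluate on cones through $\had$. It is \emph{cuspidal} if it is a sum of Hecke eigenvectors with the eigenvalues of cusp forms on $\GL_m$. For $m=1$, non-zero symbols exist exactly for odd $\eta$.

For $k\le d<n$, discarding the flags without a member of dimension $d$ gives a map of complexes
\begin{equation}\label{cut}
C_\bullet(\Q^n)\longrightarrow\bigoplus_{\dim W=d}\big(C(W)\otimes B(\Q^n/W)\big)_{\bullet-1}.
\end{equation}
A chain of faces through a $d$-face $F$ consists of a chain in $F$ and a chain in $K_F$. So, up to a fixed sign, (\ref{cut}) sends $\had(P)$ to $\sum_F\had(F)\otimes\had(K_F)$. In particular, the face sum (\ref{facesum}) lies in $\Sim_k(\lambda)$ for every symbol $\tau$.

\section{Cohomology in low degrees}

Let $\kappa\in\Z^m$ be a weight. We put $H^q(\kappa)=H^q(\Gamma_m,V_\kappa)$ and $b_i=\kappa_i-i$.

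Let $T=(T_0,\dots,T_p)$ be an ordered partition of $\{1,\dots,m\}$. List the elements of $T_0$ in increasing order, then those of $T_1$, and so on. This gives the \emph{listing} $t(1),\dots,t(m)$ of $T$. Let $\ell(T)$ be its number of inversions. Cutting the sequence $(b_{t(i)}+i)_i$ into pieces of lengths $|T_0|,\dots,|T_p|$ gives weights $\kappa^T_0,\dots,\kappa^T_p$. If $Q$ is the block upper triangular group with these block sizes, the theorems of van Est and Kostant give
\begin{equation}\label{kostant}
H^q(\Gamma_m\cap Q,V_\kappa)=\bigoplus_T\Big(\bigotimes_jH^*(\kappa^T_j)\Big)^{q-\ell(T)},
\end{equation}
where $T$ runs over the partitions with the given sizes (see \cite{Schwermer} and \cite[Chapter~4]{HR}). The formula is compatible with tensoring the coefficients by a representation of the Levi factor.

Let $\res_T$ be the $T$-component of the restriction from $\Gamma_m$. Restriction from $Q$ to a smaller such group is given by applying these maps to the factors in (\ref{kostant}). Hence $\res_Tx\ne0$ whenever $\res_{T'}x\neq0$ for a refinement $T'$ of $T$. For $1\le j<m$, we write $\rho_j$ for $\res_T$ with
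$$T=\big(\{1,\dots,j-1,j+1\},\{j,j+2,\dots,m\}\big).$$

We require four facts on automorphic forms. All of these are everywhere unramified, and discrete and cuspidal representations may be twisted by real powers of $|\det|$. The \emph{cohomology} of a module is its $(\mathfrak{sl}_m,\operatorname O(m))$-cohomology with coefficients in $V_\kappa$.

\medskip\noindent
(A) By Franke \cite[Theorems 14, 18 and 19]{Franke}, $H^*(\kappa)$ is the cohomology of the space $\cal A$ of automorphic forms with the generalized infinitesimal character of $V_\kappa^*$ and the same action of positive scalars. This space has a finite filtration whose quotients are direct sums of modules $M(T,\Pi)$. There is one such module for each partition $T$ and each family $\Pi$ of discrete representations $\Pi_j$ with the infinitesimal characters of the duals of $V_{\kappa_j^T}$. Here $T$ is ordered so that the means of $b$ over its parts do not decrease, and ties are broken in a fixed way. The module is induced from the product of the $\Pi_j$ and a polynomial algebra. Its cohomology is the tensor product of the cohomologies of the $\Pi_j$, with degrees raised by $\ell(T)$. The discrete spectrum, where $p=0$, is the smallest step of the filtration. (No Weyl group invariants have to be taken, because the $b_i$ are distinct.)

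\medskip\noindent
(B) Suppose that $x\in H^*(\kappa)$ comes from a step of the filtration and that its image $\bar x$ in the quotient belongs to $M(T,\Pi)$. Then $\res_Tx$ is the natural image of $\bar x$ in $\bigotimes_jH^*(\kappa^T_j)$. Indeed, $\res_T$ is induced by the part of the constant term along $Q$ on which the Levi factor has the infinitesimal character given by $T$. This part vanishes on the smaller steps, by the definition of the filtration \cite[Section~6]{Franke}. The module $M(T,\Pi)$ is realized by main values of derivatives of Eisenstein series. As the $b_i$ are distinct, only the identity term of their constant terms contributes to this part. The filtration can be chosen so that different exponents, that is, different vectors of means, lie in different steps.

\medskip\noindent
(C) The space $\cal A$ and its filtration split according to cuspidal supports \cite{FS}. A \emph{support} is a multiset of cuspidal representations of groups $\GL_d$ whose sizes add up to $m$. Their infinitesimal characters divide the numbers $b_i$ into \emph{clusters}. To a tensor product of classes in (\ref{kostant}) we assign the union of their supports, with the twists of normalized induction. By Jacquet \& Shalika \cite{JS}, the support is determined by the eigenvalues of the Hecke operators of $\GL_m$. So Hecke equivariant maps preserve supports.

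\medskip\noindent
(D) By M\oe glin \& Waldspurger \cite{MW}, a discrete representation of $\GL_m$ is built from $\beta$ copies of a cuspidal representation of $\GL_\alpha$, where $m=\alpha\beta$. By unitarity, its numbers $b_i$ are symmetric about their mean.

For $\alpha=1$, it is a character and $\kappa$ is constant. If $\kappa$ is flat, the cohomology is the exterior algebra on the Borel classes of degrees $4i+1$ with $3\le2i+1\le m$. If not, the cohomology is zero for odd $m$, and for even $m$ it begins in degree $m$ with the Euler class.

For $\alpha\ge2$, the archimedean component is cohomologically induced from $\GL_\beta(\C)^{\lfloor\alpha/2\rfloor}$, times $\GL_\beta(\R)$ if $\alpha$ is odd \cite{Speh}. By \cite{VZ}, it has no cohomology below degree
$$\tfrac14m(m+1-\beta)\ \text{ for even }\alpha,\qquad\tfrac14(m+1)(m-\beta)\ \text{ for odd }\alpha.$$
This number is $m-1$ for $(\alpha,\beta)=(2,1),(3,1),(2,2)$, and is at least $m$ otherwise.

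\begin{lemma}\label{list}
Apart from the character for flat $\kappa$, no $M(T,\Pi)$ has cohomology below degree $m-1$, and only the following can have cohomology in degree $m-1$:
\begin{itemize}
\item[\rm(1)] the discrete representations with $(\alpha,\beta)=(2,1),(3,1),(2,2)$;
\item[\rm(2)] a cusp form on $\{1,m\}$ and a character on $\{2,\dots,m-1\}$, where $m\ge3$ and $\kappa_2=\dots=\kappa_{m-1}$ is odd;
\item[\rm(3)] two characters on $(\{2,\dots,m\},\{1\})$, where $\kappa_2=\dots=\kappa_m$ and $\kappa_1+m$ are odd;
\item[\rm(4)] two characters on $(\{m\},\{1,\dots,m-1\})$, where $\kappa_1=\dots=\kappa_{m-1}$ and $\kappa_m+m$ are odd.
\end{itemize}
\end{lemma}

\begin{proof}
For one part, this is (D). Two parts of sizes $m'$ and $m''$ give at least $m'm''/2$ inversions, since reflecting both sets of numbers $b_i$ in their means turns each pair that is not inverted into one that is. Parts carrying characters are intervals, so two of them give $m'm''$ inversions. Let $I$ be the number of inversions of this last kind.

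If all parts carry characters, then $I\ge m-1$, with equality only for the partitions in (3) and (4). Otherwise, let $j\ge1$ parts, of total size $N$, carry other representations. The degree is then at least
$$(N-j)+j(j-1)+\tfrac12N(m-N)+I=m+j(j-2)+\tfrac12(N-2)(m-N)+I.$$
With more than one part, this is below $m$ only for $j=1$, $N=2$ and $I=0$. Degree $m-1$ then requires exactly $m-2$ inversions, which gives the partition in (2). In each case the characters contribute in degree zero. So their weights $\kappa_j^T$ are flat, and this gives the parity conditions.
\end{proof}

The next lemma is a form of Borel's stability theorem; compare \cite{LiSun}.

\begin{lemma}\label{stable}
For $m\ge2$, the restriction $H^q(\Gamma_m,\C)\to H^q(\Gamma_{m-1},\C)$ is bijective for $q\le m-2$ and injective for $q=m-1$.
\end{lemma}

\begin{proof}
For $\kappa=0$, parity excludes (2)--(4). Case (1) is excluded because $s_2=s_3=0$ and $H^2(\SL_3(\Z),\C)=0$ \cite{Soule}. So ${\cal A}/\C$ has no cohomology below degree $m$. Hence the exterior algebra on the Borel classes maps to $H^q(\Gamma_m,\C)$ bijectively for $q<m$ and injectively for $q=m$. Now compare $m$ with $m-1$.
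\end{proof}

\begin{proposition}\label{low}
Let $\kappa$ not be flat. Then $H^q(\kappa)=0$ for $q<m-1$, and for all $q$ if $m=1$. Each non-zero summand of $H^{m-1}(\kappa)$ with a fixed support is of one of the following kinds.
\begin{itemize}
\item[\rm(a)] It is cuspidal, and $m\in\{2,3\}$.
\item[\rm(b)] We have $m=4$, $\kappa_1=\kappa_2$, $\kappa_3=\kappa_4$, and $\rho_2$ is injective on it.
\item[\rm(c)] It is a line attached to an eigenform $f$ of weight $w=\kappa_1-\kappa_m+m$ with cluster $\{b_1,b_m\}$, where $m\ge3$ and $\kappa_2=\dots=\kappa_{m-1}$ is odd. For $m\ge4$, the map $\rho_{m-1}$ is injective on it. For $m=3$, every such $f$ occurs, and with $\delta=\kappa_1-2\kappa_2+\kappa_m$,
\begin{align*}
\rho_2=0&\iff\delta=1\text{ and }L(f,w/2)=0,\\
\rho_1=0&\iff\delta=-1\text{ and }L(f,w/2)=0.
\end{align*}
\item[\rm(d)] It is a line whose clusters are singletons, $\kappa_1>\kappa_2=\dots=\kappa_m$, the numbers $\kappa_2$ and $\kappa_1+m$ are odd, and $\rho_1$ is injective on it. For $m=2$, it occurs for all such $\kappa$.
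\item[\rm(e)] We have $m\ge3$, $\kappa_1=\dots=\kappa_{m-1}$, and $\rho_{m-1}$ is injective on it.
\end{itemize}
\end{proposition}

\begin{proof}
The vanishing follows from Lemma~\ref{list}. The modules listed there have different supports, except for (3) and (4) when $\kappa$ is constant. In (2)--(4), the cohomology in degree $m-1$ is a line. Cuspidal classes and classes of degree zero inject into the cohomology of the Levi factor. So, by (B), a class with non-zero image in one of these lines has $\res_T\ne0$.

\emph{Case} (1). The cuspidal representations give (a). For $(\alpha,\beta)=(2,2)$, the infinitesimal character gives $\kappa_1=\kappa_2$ and $\kappa_3=\kappa_4$. The constant term embeds the archimedean component $J$ in the induced representation $I$ belonging to $(\{1,3\},\{2,4\})$. The quotient $I/J$ is tempered up to a twist \cite{Speh}, so it has cohomology only in degrees four and five \cite[Chapter~III]{BW}. Hence $H^3(J)$ injects into $H^3(I)$, which is a product of two cuspidal classes in the target of $\rho_2$. This gives (b).

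\emph{Case} (2) \emph{with $m=3$.} Only one $M(T,\Pi)$ has this support, so the line occurs. The number $\delta$ is odd. By (B), we have $\rho_1\ne0$ for $\delta>0$ and $\rho_2\ne0$ for $\delta<0$. The other map is induced by the constant term of the Eisenstein series along the associate parabolic subgroup. By Langlands' formula, this is the archimedean intertwining operator multiplied by
$$\frac{L(f,\nu)}{L(f,\nu+1)},\qquad\nu=\frac{w+|\delta|-1}2.$$
As $b_1>b_2>b_3$, the archimedean induced representation is irreducible and the operator is an isomorphism (see \cite{Harder} and \cite[Chapters~6--8]{HR}). The Euler product does not vanish at arguments $\ge w/2+1$. So the quotient is zero exactly if $|\delta|=1$ and $L(f,w/2)=0$.

\emph{Case} (2) \emph{with $m\ge4$.} Let $x\ne0$ be in the summand. It suffices to show that $x$ restricts non-trivially to
$$T'=\big(\{1,m\},\{2,\dots,m-2\},\{m-1\}\big)\quad\text{or}\quad T''=\big(\{2,\dots,m-2\},\{1,m\},\{m-1\}\big).$$
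If $\delta\le0$, we may take $T=(\{1,m\},\{2,\dots,m-1\})$. Restricting the class of degree zero further gives $\res_{T'}x\ne0$. If $\delta>0$, then $T=(\{2,\dots,m-1\},\{1,m\})$. In the same way, $x$ restricts non-trivially to $(\{2,\dots,m-2\},\{m-1\},\{1,m\})$, and hence to $(\{2,\dots,m-2\},\{1,m-1,m\})$. The second factor of the latter restriction is a class of kind (c) on $\Gamma_3$, with $\delta+m-3\ge2$ in place of $\delta$. Its image under $\rho_2$ is non-zero, so $\res_{T''}x\ne0$.

\emph{Cases} (3) \emph{and} (4). These coincide for $m=2$. If $\kappa$ is not constant, then (B) and further restriction of the class of degree zero give (d) and (e). For $m=2$, no other module has the same support, so the line occurs.

Let $\kappa$ be constant. Then $m$ is even. The Euler class vanishes in $H^m(\kappa)$ by Sullivan \cite{Sullivan}, so it is the image of a class of degree $m-1$ of the quotient of $\cal A$ by the character. Hence the summand is zero for $m=2$ and at most a line for $m\ge4$. By (B), such a line restricts non-trivially to one of the partitions in (3) and (4). Inverse transposition, followed by reversal of the coordinates, preserves the line and exchanges the two restrictions. So both are non-zero, and we obtain (e).
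\end{proof}

By the Eichler--Shimura isomorphism, the summands (a) have total dimension $s_{\kappa_1-\kappa_2+2}$ for $m=2$. For $m=3$, their total dimension is $c_g$ if $\kappa-(g,0,-g)$ is flat. It is zero for other $\kappa$, by the symmetry in (D) and the action of $-1$.

\section{Simple valuations}

\subsection{A spectral sequence}

Fix $k$ and $\lambda$, and put $\mu=\lambda+\one$. By Theorem~\ref{flag}, the group cochains with values in $\Hom(C_\bullet,V_\mu)$ give a spectral sequence $E_r=E_r(\lambda)$,
\begin{equation}\label{ss}
E_1^{p,q}=H^q\big(\Gamma_n,\Hom(C_p,V_\mu)\big)\ \Longrightarrow\ H^{p+q-n+k}\big(\Gamma_n,\Hom(D_k,V_\mu)\big).
\end{equation}
We call $p+q-n+k$ the \emph{degree} and write $E_r^{(i)}$ for the part of degree $i$. By (\ref{simhom}), $E_\infty^{(0)}$ is the graded space of a filtration of $\Sim_k(\lambda)$. So each non-zero simple valuation has a \emph{leading term} in $E_\infty^{(0)}$. As $\GL_n(\Q)$ acts on all coefficient modules, the Hecke operators act on (\ref{ss}).

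For a $k$-element set $S\subset\{1,\dots,n\}$, put $\kappa_i=\lambda_i$ for $i\in S$ and $\kappa_i=\lambda_i+1$ for $i\notin S$. Put $b_i=\kappa_i-i$ as before. The sequence $b$ is non-increasing, so the multiset of its values determines $S$. We note that
\begin{equation}\label{gap}
b_i-b_{i+2}\ge2\quad\text{unless $i\in S$ and $\lambda_i=\lambda_{i+2}$.}
\end{equation}

A \emph{word} $u$ consists of such a set $S$ and an ordered partition $T=(T_0,\dots,T_p)$ of $\{1,\dots,n\}$ such that $S\subset T_0$ and $b$ is injective on $T_0$. The parts $T_j$ are its \emph{blocks}. Their weights $\kappa_j^T$ are defined as before, and we put
$$H(u)=\bigotimes_jH^*(\kappa_j^T).$$
A class of cohomological degree $q$ has \emph{excess} $q-|T_0|+k$ on the first block and $q-|T_j|+1$ on a later block.

\begin{lemma}\label{words}
We have $E_1=\bigoplus_uH(u)$, and the degree is $\ell(T)$ plus the sum of the excesses. The differential $d_1$ preserves $S$. Its components correspond to the ways of splitting one block in two so that a word results, and each is a non-zero multiple of the corresponding map $\res$.
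\end{lemma}

\begin{proof}
The group $\Gamma_n$ is transitive on flags with given dimensions. By Shapiro's lemma, $E_1$ is the sum of the spaces $H^*(\Gamma_n\cap Q,(\Lambda^kW_0)^*\otimes V_\mu)$. Now apply (\ref{kostant}), and Pieri's rule to the first factor. This gives the decomposition and the statement for later blocks.

When the first block is split, restriction to the stabilizer of some $W'\subset W_0$ is followed by the projection $(\Lambda^kW_0)^*\to(\Lambda^kW')^*$. Filter $(\Lambda^kW_0)^*$ with quotients $(\Lambda^iW'\otimes\Lambda^{k-i}(W_0/W'))^*$. By Kostant's theorem and Pieri's rule, the $i$th quotient contributes to the cohomology of the unipotent radical irreducible Levi modules indexed by pairs of subsets $S,T'$ of $T_0$ with $|T'|=\dim W'$ and $|S\cap T'|=i$. If $b$ is injective on $T_0$, the module indexed by $(S,T')$ occurs only once in this list, since its infinitesimal character determines both sets. So the projection to the quotient $i=k$ is bijective on it for $S\subset T'$ and zero otherwise.
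\end{proof}

By (C), the spectral sequence is the direct sum of its parts with fixed support. The support determines $S$.

Replacing $C_\bullet$ by $B_\bullet$ gives a spectral sequence $E_r^{\St}$ that converges in degree zero to the space of symbols. It has the same description, with $S=\emptyset$ and all blocks treated as later blocks. Let $\lambda=(\lambda',\lambda'')$ with $\lambda'\in\Z^d$ and $k\le d<n$. Take cross products of cochains, pull them back from $\Gamma_d\times\Gamma_{n-d}$ to the stabilizer of $\Z^d$, and apply Shapiro's lemma and (\ref{cut}). This gives a morphism of spectral sequences
\begin{equation}\label{product}
\times:\ E_r(\lambda')\otimes E_r^{\St}(\lambda'')\longrightarrow E_r(\lambda).
\end{equation}
Up to signs, it is concatenation of words on $E_1$, and it is the face sum on the limit in degree zero. It adds degrees and unites supports.

\subsection{Reduced words}

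A block is \emph{flat} if its weight is flat. The values of $b$ on it are then consecutive integers. If the first block is flat, then $S$ consists of its $k$ smallest elements, because $\mu_i-i$ is strictly decreasing. Call the first block \emph{minimal} if it has size $k$, and a later block minimal if it has size one. By Proposition~\ref{low},
\begin{equation}\label{negative}
\text{negative excess occurs only on flat blocks that are not minimal.}
\end{equation}
A word is \emph{reduced} if $\ell(T)=0$, all its flat blocks are minimal, and no two neighbouring blocks have a flat union.

\begin{lemma}\label{reduce}
We have $E_2^{(i)}=0$ for $i<0$. A $d_1$-cocycle of degree zero is a coboundary if and only if its components on all reduced words vanish.
\end{lemma}

\begin{proof}
Joining two neighbouring blocks of a reduced word gives a word without classes of negative degree, by (\ref{negative}). So coboundaries of degree zero have no reduced components.

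We may ignore words with a non-flat block of size one, as $H(u)=0$ for them. Filter $E_1$ first by $\ell(T)$ and then by the sum of $|T_j|-1$ over the non-flat blocks. A splitting either increases $\ell(T)$ or preserves the listing. In the latter case, it decreases the second number unless the split block is flat. Hence the graded complex is a direct sum of complexes, in each of which $S$, the listing and the non-flat blocks are fixed.

In such a summand, the remaining positions fall into maximal intervals on which $b_{t(i)}+i$ is constant. An interval of length $l$ contributes a complex $K(l,j)$. This is the sum of the spaces $\bigotimes_iH^*(\Gamma_{m_i},\C)$ over the compositions $l=m_1+m_2+\cdots$ with $m_1\ge j$, graded by total excess. Here $j=k$ if the interval contains the first position, and $j=1$ otherwise. The summand is the tensor product of these complexes and of the cohomologies of the non-flat blocks, with degrees raised by $\ell(T)$.

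The complex $K(j,j)$ lies in degrees $\ge0$. We claim that for $l>j$ the cohomology of $K(l,j)$ lies in degrees $\ge1$. Filter by the position $l-m$ of the last cut that is at most $l-2$, with $m=l$ if there is no such cut. For fixed $m$, the only optional cut to the right of $l-m$ is at $l-1$. It gives the two-term complex
$$H^*(\Gamma_m,\C)\longrightarrow H^*(\Gamma_{m-1},\C)\otimes H^0(\Gamma_1,\C).$$
By Lemma~\ref{stable}, its kernel and cokernel have excess at least one. The graded piece is this complex, tensored with $K(l-m,j)$ if $m<l$. The claim follows by induction on $l$.

So the graded complex has no cohomology in negative degrees. In degree zero, its cohomology is the degree zero part of the reduced words, each of which is a summand by itself. A cocycle without reduced components can therefore be pushed through the finite filtration by subtracting coboundaries.
\end{proof}

In particular, $E_\infty^{(0)}\subset E_2^{(0)}$. For each block of a reduced word $u$, we select the following classes of excess zero.
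\begin{itemize}
\item On a flat block, we take the line $H^0$.
\item On a non-flat later block, we take the summands (a) of Proposition~\ref{low}.
\item A non-flat first block has classes of excess zero only if $k=1$, say $S=\{a\}$. We take the summands (a). If $a=1$, we take the line (d). If the block has size three, we also take the lines (c) with $L(f,w/2)=0$, provided that $\delta=1$ and $a\ne2$, or that $\delta=-1$ and $a=2$.
\end{itemize}
Let $G(u)\subset H(u)$ be the tensor product of the selected spaces, and let $G$ be the sum of the $G(u)$ over all reduced words.

\begin{lemma}\label{detect}
The reduced components of a $d_1$-cocycle of degree zero lie in $G$. Hence they embed $E_2^{(0)}$ in $G$.
\end{lemma}

\begin{proof}
Let $x$ be the cocycle, $u$ a reduced word with $x_u\ne0$, and $B$ a non-flat block of $u$ that contains $i$ and $i+1$. Split $B$ into
$$B'=\{\dots,i-1,i+1\},\qquad B''=\{i,i+2,\dots\},$$
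as in the definition of the maps $\rho_j$. We make two assumptions. If $B$ is the first block, then $S\subset B'$. If $B$ is a later block that begins with $i$, then $\lambda_i>\lambda_{i+1}$. The result is a word $v$ with one inversion.

Let $v'\ne u$ be a word obtained by joining two neighbouring blocks of $v$. It still has one inversion. A block of $v'$ containing $i$ and $i+2$ is not flat, by (\ref{gap}) and $i\notin S$. A block containing $i-1$ and $i+1$ is not flat either. For $i-1\in B$ this holds because $b$ is injective on $B$, and otherwise it follows from (\ref{gap}) and the second assumption. Since $u$ is reduced, all flat blocks of $v'$ are minimal. By (\ref{negative}), $H(v')$ has no part of degree zero. So the vanishing of $d_1x$ on $v$ says that the map $\rho_j$ in question annihilates $x_u$.

For a later block, this applies to every $\rho_j$, except to $\rho_1$ when the first two entries of the weight agree. By Proposition~\ref{low}, only (a) remains. Note here that $\delta=1$ implies $\kappa_1>\kappa_2$.

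For the first block, of size $m$, we have $a=1$ or $\kappa_{a-1}>\kappa_a$. In (b), this gives $a\in\{1,3\}$, so $\rho_2$ applies. In (c) with $m\ge4$ and in (e), it gives $a\ne m-1$, so $\rho_{m-1}$ applies. In (d), it gives $a\le2$, and $\rho_1$ applies for $a=2$. In (c) with $m=3$, the map $\rho_1$ applies for $a=2$ and $\rho_2$ applies for $a\ne2$. What remains are the selected classes.
\end{proof}

Write $G=G^{\rm reg}\oplus G^{\rm exc}$, where $G^{\rm exc}$ collects the products whose first factor is a line (d) on a block of size $m\ge3$. The supports occurring in $G^{\rm exc}$ are called \emph{exceptional}. For these,
\begin{equation}\label{exc}
k=1,\quad S=\{1\},\quad\lambda_1-2\ge\lambda_2=\dots=\lambda_m,\quad\lambda_2\text{ is even},\quad\lambda_1+m\text{ is odd}.
\end{equation}

\begin{lemma}\label{excsupport}
All elements of $G$ with a given exceptional support lie in $G^{\rm exc}$ and have the same first block. This block contains every $i$ for which $\lambda_i$ is even and $\{b_i\}$ is a cluster.
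\end{lemma}

\begin{proof}
By (\ref{exc}), the $b_i$ are distinct. In $G$, a later block is either a cluster of size two or three, or a singleton $\{i\}$ with $\lambda_i$ odd. This proves the second statement. Hence every first block that occurs with this support contains $2,\dots,m$. It carries (d), because $\{b_1\}$ is a cluster. Exchanging the roles of two such first blocks shows that they are equal.
\end{proof}

\begin{proposition}\label{regular}
We have $\dim G^{\rm reg}=N_k(\lambda)$. The part of $E_2^{(0)}$ with non-exceptional supports is $G^{\rm reg}$, and all differentials vanish on it. Its part with at least two blocks is spanned by leading terms of simple facet sums and of face sums with cuspidal symbols in codimension two and three.
\end{proposition}

\begin{proof}
Later blocks have the weights of $\lambda+\one$, and a flat first block has the weight $(\lambda_1,\dots,\lambda_k)$. This gives the corresponding rows of the table, and shows that reducedness amounts to admissibility. For a first block $(y+r,y)$, the choices $a=1,2$ give the weights $(y+r,y+1)$ and $(y+r+1,y)$. For $(y+g,y,y-h)$, the choices $a=1,2,3$ give weights with middle entries $y+1$, $y$, $y+1$ and with successive differences
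$$(g-1,h),\qquad(g+1,h-1),\qquad(g,h+1).$$
Counting the selected classes gives the remaining rows.

Next, each factor of $G^{\rm reg}$ survives in the spectral sequence of its own block, namely $E_r$ for the first block and $E_r^{\St}$ for a later one. For a minimal block there is no other word, and for a cuspidal class there is no other word with the same support. For a selected line (c), the only other word with the same support is the target of the map $\rho_j$ that vanishes. For (d) with $m=2$, the only other word is $(\{1\},\{2\})$, whose weights are odd.

By (\ref{product}), all elements of $G^{\rm reg}$ are permanent cycles, and the products are leading terms of iterated face sums. Lemmas \ref{reduce}, \ref{detect} and \ref{excsupport} complete the proof.
\end{proof}

\section{The classification of tensor valuations}

It remains to eliminate the exceptional supports and to treat valuations that are not simple. Both steps depend on the same obstruction.

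\subsection{Extension by two dimensions}

\begin{proposition}\label{obstruction}
Let $n=d+2$ with $d\ge k$, and let $\oZ\in\Val_k^d(\lambda)$ have a non-zero restriction $\oZ_0\in\Sim_k(\lambda')$ to $\lp d$. Then either $\lambda$ is flat and $d=k$, or all of the following hold.
\begin{itemize}
\item[\rm(1)] We have $k=1$, and $\lambda-(r,0,\dots,0)$ is flat for some $r\ge2$ with $r+d$ odd.
\item[\rm(2)] The leading term of $\,\oZ_0$ has $S=\{1\}$, and its clusters are singletons.
\item[\rm(3)] The space $E_\infty^{(0)}(\lambda)$ has no part with exceptional support.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma~\ref{restrict}, $\lambda''=(\lambda_{n-1},\lambda_n)$ is flat. For each rational $d$-dimensional subspace $W$, choose a centrally symmetric probability measure $\theta_W$ without atoms on the circle of rays in the annihilator $W^\perp$. Put
$$\oY_\theta(P)=\sum_W\int\oZ(P^\xi)\,d\theta_W(\xi).$$
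This is the sum of $\oZ(F)$ over the $d$-faces of $P$, weighted by the measures of their normal cones. It is a translation invariant and $k$-homogeneous valuation. So is $\oZ^\circ(P)=\sum_F(-1)^{\dim F}\oZ(F)$, where $F$ runs over all non-empty faces \cite{Sallee}. Both $\oY_\theta$ and $\frac12(\oZ+(-1)^d\oZ^\circ)$ agree with $\oZ$ in dimensions up to $d$. In dimension $d+1$, both equal half the sum of $\oZ$ over the facets. Their difference $X$ is therefore simple, and for $\gamma\in\Gamma_n$,
\begin{equation}\label{cobound}
\gamma X-X=\oY_{\gamma\theta-\theta}.
\end{equation}

The module $\St_2$ consists of the divisors of degree zero on the rational projective line. A symmetric measure of total mass zero without atoms, evaluated on normal cones, is thus a linear form on $\St_2$. Taking $W=\Q^d$, we obtain a class
$$\omega=[\gamma\mapsto\gamma\theta_W-\theta_W]\in H^1\big(\Gamma_2,\Hom(\St_2,V_{\lambda''+\one})\big).$$
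The right side of (\ref{cobound}) factors through (\ref{cut}). On the stabilizer of $W$, its $W$-component is $\oZ_0\otimes(\gamma\theta_W-\theta_W)$. So it represents $\oZ_0\times\omega$, and (\ref{cobound}) says that $\oZ_0\times\omega=0$.

We have $\omega\ne0$. Otherwise there would be an $\SL_2(\Z)$ invariant additive function on rational planar cones with total mass one. Its common value $c$ on the unimodular cones would satisfy $c=2c$ and $4c=1$. In $E_1^{\St}(\lambda'')$, only the word $(\{2\},\{1\})$ has non-zero cohomology, since $H^*(\Gamma_2,\det)=0$. So $\omega$ is represented by a generator of that word.

Let $x$ be a non-zero component with fixed support of the leading term of $\oZ_0$. Then $x\times\omega=0$ in $E_\infty$. By Lemma~\ref{reduce}, $x$ has a non-zero component on a reduced word $u$. Hence $x\times\omega$ has a non-zero component on $v=(u,\{n\},\{n-1\})$.

Suppose that a $d_1$-coboundary of degree one has a non-zero component on $v$. Joining the last two blocks of $v$ gives a word without cohomology. Joining any others preserves the inversion, so by (\ref{negative}) the joined block must be flat. As $u$ is reduced, it must be the union of $\{n\}$ and the last block of $u$. By (\ref{gap}), we get $d\in S$ and $\lambda_d=\lambda_n$. Thus $u$ is a single flat block, $d=k$, and $\lambda$ is flat.

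In all other cases, $x\times\omega\ne0$ in $E_2^{(1)}$, so it is killed by a higher differential. By Proposition~\ref{regular}, its support is exceptional. Since $\{b_n\}$ is a cluster and $\lambda_n$ is even, Lemma~\ref{excsupport} gives $m=n$ in (\ref{exc}). This proves (1) and (2). For such $\lambda$, the space $G^{\rm exc}$ is at most a line, because no later block has non-zero multiplicity. Since a differential is non-zero on it, (3) follows.
\end{proof}

We recall from \cite[Section~7]{LS} that $\oL_1^r$ is non-zero on segments for even $r\ge2$. For odd $r\ge3$, it vanishes on segments but not on triangles.

\subsection{Exceptional supports}

\begin{lemma}\label{pyramid}
For $n\ge3$ and $r\ge1$, every simple, translation invariant and $\Gamma_n$ equivariant valuation $\oZ:\lp n\to\Sym^r\C^n$ vanishes.
\end{lemma}

\begin{proof}
Let $n=3$. We have $N_k(r,0,0)=0$, since $s_2=z_4=z_6=0$. By (\ref{exc}), an exceptional support requires $r$ to be even. It is then excluded by Proposition~\ref{obstruction}\,(3), applied to $\oL_1^r$ with $d=1$. So Proposition~\ref{regular} gives the claim.

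Let $n\ge4$, and assume the claim for $n-1$. Regard symmetric tensors as polynomials in $e_1,\dots,e_n$. For non-empty $P\in\lp{n-1}$, put
$$\oY(P)=\oZ\big(\operatorname{conv}(P\cup\{e_n\})\big),\qquad I(P)=\int_P(e_n-x)^r\,dx.$$
Both are simple and $\Gamma_{n-1}$ equivariant valuations. For both, translating $P$ by $y$ has the effect of substituting $e_n-y$ for $e_n$. For $\oY$, this follows by applying a shear and a translation to the pyramid. Hence, for every $c$, the coefficient of the highest power of $e_n$ occurring in $\oY-cI$ is translation invariant. By the Betke \& Kneser Theorem, we can choose $c$ so that $e_n^r$ does not occur. The induction hypothesis then gives $\oY=cI$.

Let $\Delta_n$ be the standard simplex. The polynomial $\oZ(\Delta_n)=cI(\Delta_{n-1})$ is symmetric in $e_1,\dots,e_n$. Comparing the coefficients of $e_n^r$ and $e_1^r$ gives
$$c\int_{\Delta_{n-1}}dx=c\int_{\Delta_{n-1}}(-x_1)^r\,dx,$$
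so $c=0$. Thus $\oZ$ vanishes on all unimodular simplices. By \cite{BK}, these determine a valuation.
\end{proof}

\begin{proposition}\label{noexc}
For every $\lambda$, the space $E_\infty^{(0)}$ has no part with exceptional support.
\end{proposition}

\begin{proof}
Fix an exceptional support, let $m$ be as in (\ref{exc}), and consider only the parts with this support. Split $\lambda=(\lambda',\lambda'')$ after the $m$th entry. By Lemma~\ref{pyramid}, $\Sim_1(\lambda')=0$. This settles the case $m=n$. For $m<n$, it shows that $E_r'=E_r(\lambda')\otimes E_r^{\St}(\lambda'')$ converges to zero in degree zero.

By (\ref{product}), $E_1'$ is the subcomplex of $E_1$ given by the words in which $\{1,\dots,m\}$ is a union of initial blocks. We claim that $E_1/E_1'$ has no cohomology in degree zero.

Suppose that a listing begins with a permutation of $1,\dots,m$. Since $b$ is strictly decreasing, a flat block covering the positions $m$ and $m+1$ would need $t(m)=m$. Its weight would then contain the odd entry $\lambda_m+1$, which is impossible. Hence each summand of the graded complex in the proof of Lemma~\ref{reduce} lies in $E_1'$ or contains no word of $E_1'$. So that proof applies to the quotient. The proof of Lemma~\ref{detect} applies as well, because the word $v$ constructed there is outside $E_1'$ whenever $u$ is. Thus the cohomology of $E_1/E_1'$ in degree zero embeds in the sum of the $G(u)$ with $u$ outside $E_1'$. This is zero by Lemma~\ref{excsupport}, which proves the claim.

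Consequently, $E_2'\to E_2$ is surjective in degree zero and injective in degree one. These two properties pass from each page to the next. Indeed, any preimage of a cycle of degree zero is a cycle, and an element of degree one whose image is a boundary is itself a boundary. Hence $E'_\infty\to E_\infty$ is surjective in degree zero.
\end{proof}

\subsection{Proof of Theorems \ref{structure} and \ref{dimension}}

By Propositions \ref{regular} and \ref{noexc}, we have $E_\infty^{(0)}=G^{\rm reg}$. Hence $\dim\Sim_k(\lambda)=N_k(\lambda)$. For $n\ge4$, a cutting with only one block contributes only if $k=n$, and then it gives the volume $\oL_n$. So, for $k<n$, the space $\Sim_k(\lambda)$ is spanned by the face sums of Proposition~\ref{regular}.

By Lemma~\ref{restrict}, all valuations in $\Val_k(\lambda)$ are simple if $\lambda_n$ is odd. Let $\lambda_n$ be even. By the same lemma, $\Val_k^{n-1}(\lambda)/\Sim_k(\lambda)$ is spanned by facet sums and has dimension $N_k(\lambda_1,\dots,\lambda_{n-1})$.

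Finally, suppose that $\Val_k^d(\lambda)/\Val_k^{d+1}(\lambda)\ne0$ for some $d\le n-2$. Then $(\lambda_{d+1},\dots,\lambda_n)$ is flat, and Proposition~\ref{obstruction} applies to the restrictions to $\lp{d+2}$.

In its first alternative, $\lambda$ is flat and $d=k$. The quotient embeds in the line spanned by $k$-dimensional volume, and it is spanned by $\oL_k$.

In the second alternative, $k=1$, the weight $\lambda-(r,0,\dots,0)$ is flat, and $r+d$ is odd. Lemma~\ref{pyramid} gives $d\le2$. So $d=1$ for even $r$ and $d=2$ for odd $r$. By Proposition~\ref{obstruction}\,(2), the leading terms of all restrictions to $\lp d$ lie in one line, namely that of the flat block for $d=1$ and the line (d) for $d=2$. The quotient is therefore at most one-dimensional, and it is spanned by $\oL_1^r$.

Conversely, $\oL_k$ and $\oL_1^r$ give such a non-zero quotient exactly in the cases (i) and (ii) of Theorem~\ref{dimension}. This proves both theorems.\qed

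\subsection{Proof of Corollaries \ref{contra} and \ref{Lvalue}}

Let $\lambda=(0,\dots,0,-r)$ and $n\ge4$. The only possible first block is $(0,\dots,0)$ of length $k$. The only possible later blocks are $(-r)$, for odd $r$, and $(0,-r)$, with multiplicity $s_{r+2}$. For even $r$, the term $N_k(0,\dots,0)$ adds the facet sum of the volume in degree $n-1$. For $\lambda+\one$, no first block has non-zero multiplicity. This proves Corollary~\ref{contra}.

Let $\lambda=(h-2,1,1-h)$. Then $\epsilon=0$, so the non-simple facet sums, together with zero, form a complement of $\Sim_1(\lambda)$ in $\Val_1(\lambda)$. By (\ref{product}), the simple facet sums and face sums lie in the step $p\ge1$ of the filtration of $\Sim_1(\lambda)$. By Propositions \ref{regular} and \ref{noexc}, they span it. The quotient corresponds to the cutting with one block, which has multiplicity $z_{2h}$. This proves Corollary~\ref{Lvalue}.\qed

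\end{document}
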